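# KURANISHI FAMILIES OF COMPACT 2-PSEUDOCONCAVE CR SUBMANIFOLDS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that every compact, generic, 2-pseudoconcave CR submanifold $\mathbf M\subset\mathbf G$, of any codimension, has a Kuranishi family. This is a family of complex structures $\mathbf G_s$ on a neighborhood of $\mathbf M$, parameterized by a finite-dimensional complex space, such that every CR structure close to the induced one comes from an embedding of $\mathbf M$ into some $\mathbf G_s$. No cohomology group is assumed to vanish. We deduce that the embedding $\mathbf M\subset \mathbf G$ is stable if and only if the parameter space is zero-dimensional.

## 1. Introduction.

Let $\mathbf G$ be a complex manifold of dimension $n$, with $\mathbf CT(\mathbf G)=T'(\mathbf G)\oplus T''(\mathbf G)$ and corresponding projections $\pi',\pi''$. Let $\mathbf M\subset\mathbf G$ be a compact $C^\infty$ submanifold of real codimension $m\ge1$. We assume that $\mathbf M$ is generic, so that it is locally given by real equations $\rho_1=\dots=\rho_m=0$ with $\partial\rho_1\wedge\dots\wedge\partial\rho_m\neq0$. Its CR structure is the bundle
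$$V=T''(\mathbf G)|_{\mathbf M}\cap\mathbf CT(\mathbf M).$$
We call $\mathbf M$ *2-pseudoconcave* if, at every point and for every $\theta\in\mathbb R^m\setminus\{0\}$, the Levi form of $\sum\theta_k\rho_k$ has at least two negative eigenvalues on $\overline V$. We write $H^r(\mathbf M,T')$ for the $\bar\partial_{\mathbf M}$-cohomology of smooth forms with values in $T'(\mathbf G)|_{\mathbf M}$.

Fix a complement $E$ of $V$ in $\mathbf CT(\mathbf M)$ and identify it with $T'(\mathbf G)|_{\mathbf M}$ by means of $\pi'$. An almost CR structure close to $V$ is the graph $V_\mu$ of a smooth bundle map $\mu:V\to E$. We call $\mu$ a *CR structure* if $V_\mu$ is closed under brackets. We denote $C^k$-norms by $|\cdot|_k$.

By a *family of almost complex structures* on a neighborhood $W$ of $\mathbf M$ we mean a $T'(\mathbf G)$-valued $(0,1)$-form $\varphi(t)$, where $t$ lies in a ball $B\subset\mathbb C^h$. We require that $\varphi$ be smooth on $W\times B$ and holomorphic in $t$, with $\varphi(0)=0$. The $(0,1)$-vectors of the structure $\varphi(t)$ are the vectors $Z+\varphi(t)Z$ with $Z\in T''(\mathbf G)$. The structure is integrable exactly when
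$$N(t):=\bar\partial\varphi(t)+\tfrac12[\varphi(t),\varphi(t)]$$
vanishes.

Our main result describes all CR structures near the induced one.

**Theorem 1.** *Let $\mathbf M\subset\mathbf G$ be a compact, generic, 2-pseudoconcave $C^\infty$ submanifold. Then there exist a ball $B$ centered at $0$ in the finite-dimensional space $H^1(\mathbf M,T')$, a closed complex subspace $S\subset B$ containing $0$, and a family $\varphi(t)$, $t\in B$, on a neighborhood $W$ of $\mathbf M$, with the following properties.*

(a) *For $s\in S$ the structure $\varphi(s)$ is integrable, and so defines a complex manifold $\mathbf G_s=(W,\varphi(s))$. For $\tau\in H^1(\mathbf M,T')$ the form $\varphi'(0)\tau$ restricts on $\mathbf M$ to a representative of $\tau$.*

(b) *There exist $l\in\mathbb N$ and $\delta>0$ such that every CR structure $\mu$ with $|\mu|_l<\delta$ is induced by a $C^\infty$ embedding*
$$F_\mu:\mathbf M\to\mathbf G_{s(\mu)},\qquad s(\mu)\in S.$$
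*The map $\mu\mapsto(F_\mu,s(\mu))$ is continuous in the $C^\infty$ topologies, $F_0$ is the inclusion, and $s(0)=0$.*

(c) *The family over $S$ is semi-universal for deformations of the germ $(\mathbf G,\mathbf M)$ over Artinian algebras. This property determines the germ $(S,0)$ up to isomorphism.*

We call the embedding $\mathbf M\subset\mathbf G$ *stable* if, for every $C^\infty$-neighborhood of the inclusion, each CR structure sufficiently $C^\infty$-close to $V$ is induced by an embedding into $\mathbf G$ itself that lies in this neighborhood.

**Theorem 2.** *Under the hypotheses of Theorem 1, the embedding $\mathbf M\subset\mathbf G$ is stable if and only if $\dim_0S=0$.*

Thus stability is a formal property: it can be read off from the completed local ring of $S$. The condition $H^1(\mathbf M,T')=0$ is sufficient for it, but not necessary (see section 7). Theorem 1 has two further consequences.

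**Corollary 1.** *Under the same hypotheses, the space of CR structures on $\mathbf M$ is locally contractible at $V$ in the $C^\infty$ topology.*

**Corollary 2.** *Suppose in addition that $\mathbf G$ is compact, and that $\mathbf G\setminus\mathbf M$ has an exhaustion function whose Levi form has at least three positive eigenvalues at each point. Then Theorem 1 holds with the Kuranishi family of $\mathbf G$. In particular, every CR structure close to $V$ embeds into a small deformation of the compact manifold $\mathbf G$.*

Theorem 1 is the CR counterpart of M. Kuranishi's theorem on compact complex manifolds [Ku1]. The search for such families on CR manifolds was begun by Kuranishi [Ku2], for links of isolated singularities. For strictly pseudoconvex hypersurfaces it was continued by T. Akahori [Ak], R.-O. Buchweitz and J. Millson [BM], K. Miyajima [Mi], and Akahori, P. Garfield and J. Lee [AGL]. The intrinsic constructions in that setting avoid a loss of derivatives by keeping the contact structure fixed. This normalization is not available in higher codimension.

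For pseudoconcave manifolds, the earlier results known to us are stability theorems under extra hypotheses. Hypersurfaces were treated by R. Hamilton [Ha] and G. Kiremidjian [Ki]. P. Polyakov [P] proved stability, with a finite loss of smoothness, for regular 3-pseudoconcave submanifolds with $H^1(\mathbf M,T')=0$. C. Laurent-Thiébaut [LT] considered 2-pseudoconcave manifolds and deformations preserving $V\oplus\overline V$, when $H^1(\mathbf M,T')=0$ or the ambient space is projective space. J. Brinkschulte, C. D. Hill and M. Nacinovich [BHN] considered deformations that are trivial to infinite order along a positive divisor.

Theorem 1 restricts neither the deformation nor the cohomology. It also allows $H^2(\mathbf M,T')$ to be infinite-dimensional. It is false for 1-pseudoconcave manifolds: C. LeBrun's twistor CR manifolds of non-analytic conformal structures on $S^3$ include arbitrarily small deformations of the quadric of signature $(1,1)$ in $\mathbb{CP}^3$ that embed into no complex threefold [Le].

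The proof has two parts. In the first we construct the family on a neighborhood of $\mathbf M$. To state the result, let $\mathfrak m$ be the maximal ideal of $\mathbb C\{t\}$, and let $\mathcal I\subset\mathfrak m$ be an ideal. For a local Artinian $\mathbb C$-algebra $A$ with residue field $\mathbb C$ and maximal ideal $\mathfrak m_A$, an *$A$-point* is an element $t\in\mathbb C^h\otimes\mathfrak m_A$ annihilating $\mathcal I$. A *small extension* is a surjection $A'\to A$ whose kernel $\mathfrak j$ satisfies $\mathfrak m_{A'}\mathfrak j=0$.

**Theorem 3.** *Under the hypotheses of Theorem 1 there exist a family $\varphi(t)$ and an ideal $\mathcal I\subset\mathfrak m^2$ such that:*

(K1) *the map $\tau\mapsto[\varphi'(0)\tau|_{\mathbf M}]$ is an isomorphism $\mathbb C^h\to H^1(\mathbf M,T')$;*

(K2) *at every point of $W$ the coefficients of $N(t)$ belong to $\mathcal I$;*

(K3) *if $A'\to A$ is a small extension, $t$ is an $A$-point, and the deformation over $A$ defined by $\varphi(t)$ lifts to $A'$ on some neighborhood of $\mathbf M$, then $t$ lifts to an $A'$-point.*

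Theorem 3 belongs to the circle of results of A. Douady [D], O. Forster and K. Knorr [FK], and J. Bingener and S. Kosarew [BK]. From [D] and [FK] we take the idea of gaining compactness by passing to a larger covering. Here the larger covering must also cover a larger set, and this is where pseudoconcavity is used.

In the second part we show that *any* family satisfying (K1)–(K3) has property (b). We use a Nash–Moser iteration [M] on the embedding, as do Hamilton [Ha], S. Webster [W] and Polyakov [P]. The new feature is that the parameter $t$ moves in the whole ball $B$, through non-integrable structures, and the equations of $S$ are counted as part of the error. Condition (K3) says that the obstructions defining $S$ are linearly independent in $H^2(\mathbf M,T')$. This forces the equations of $S$ to converge quadratically along with the rest of the error. No homotopy formula in degree two is needed.

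## 2. Local trivialization with estimates.

Let $\Theta$ be the sheaf of holomorphic vector fields on $\mathbf G$. Let $\rho$ be the square of the distance to $\mathbf M$ in a Hermitian metric, and put $\Omega_a=\{\rho<a\}$. Locally $\rho=\sum\rho_k^2$ for suitable defining functions. On the common kernel of the forms $\partial\rho_k$ we have $\partial\bar\partial\rho=2\sum\rho_k\partial\bar\partial\rho_k$. Hence there is $a_0>0$ such that, for $0<a\le a_0$, the boundary $b\Omega_a$ is smooth and compact, and its Levi form has at least two negative eigenvalues.

We use the following known facts.

**Proposition 2.1.** *For $0<a<b\le a_0$ the restriction maps*
$$H^r(\Omega_b,\Theta)\to H^r(\Omega_a,\Theta)\to H^r(\mathbf M,T')$$
*are bijective for $r=0,1$ and injective for $r=2$. For $r=0,1$ these spaces are finite-dimensional.*

The statements about the first map and about finite dimension are the Andreotti–Grauert theorems for 2-concave extensions ([AG]; [HL], §§15–16). For the second map, germs of CR functions on $\mathbf M$ extend holomorphically, and the Poincaré lemma for $\bar\partial_{\mathbf M}$ holds in degree one ([AiH], [Na]; see also [HN]). So the tangential complex is a fine resolution of the sheaf $\Theta|_{\mathbf M}$ up to degree one. This gives the assertion with $H^r(\mathbf M,\Theta|_{\mathbf M})=\varinjlim H^r(\Omega_a,\Theta)$ in place of $H^r(\Omega_a,\Theta)$, which suffices.

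A *deformation* of an open set $U$ over $A$ is a sheaf of flat $A$-algebras lifting $\mathcal O_U$. Deformations of Stein sets are trivial. Across a small extension, the obstruction to lifting lies in $H^2(U,\Theta)\otimes\mathfrak j$, and two liftings differ by an element of $H^1(U,\Theta)\otimes\mathfrak j$. Proposition 2.1 and induction on the length of $A$ therefore give:

(D1) every deformation of $\Omega_a$ extends to $\Omega_{a_0}$;

(D2) a deformation of $\Omega_a$ lifts across a small extension as soon as it lifts on some neighborhood of $\mathbf M$.

In a chart $z$ we write an automorphism of the trivial deformation, equal to the identity modulo $\mathfrak m_A$, as a map $z\mapsto z+c(z)$ with $c\in\mathcal O^n\otimes\mathfrak m_A$. We call $c$ its *coordinates*. Composition is given by Taylor's formula, which is a finite sum.

A *cocycle* on a covering $\{U_\alpha\}$ is a family of such automorphisms with $g_{\alpha\beta}\circ g_{\beta\gamma}=g_{\alpha\gamma}$. It defines a deformation. A trivialization of this deformation over an open set $O$ is a family of automorphisms $h_\beta$ on $O\cap U_\beta$ with $h_\gamma=g_{\gamma\beta}\circ h_\beta$.

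The first lemma is a linear estimate with no shrinking of the domain. Write the coordinates on the unit polydisc $\Delta^n$ as $(z_1,z_2,w)$. Let $K\subset\overline\Delta{}^n$ be a closed set, possibly empty, such that
$$K\subset\{|z_1|,|z_2|<1/2\},\qquad\text{each fiber }K_w\subset\mathbb C^2\text{ is convex.}\tag{1}$$
Put $D=\Delta^n\setminus K$. For $J\subset\{1,\dots,n\}$ put $\bar\partial^J=\prod_{j\in J}\bar\partial_j$, where $\bar\partial_j=\partial/\partial\bar z_j$. Let $\Pi$ be the Cauchy integral over the distinguished boundary. It projects $C^\infty(\overline\Delta{}^n)$ onto its subspace of holomorphic functions.

**Lemma 2.2.** *For $u\in C^\infty(\overline\Delta{}^n)$,*
$$\sup_D|u-\Pi u|\le C\sum_{J\ne\emptyset}\sup_D|\bar\partial^Ju|.\tag{2}$$

**Proof.** Let $C_j$ be the Cauchy integral in $z_j$, and let $T_j$ be the Cauchy–Green operator of the disc in $z_j$. Then $C_j=1-T_j\bar\partial_j$, the operator $T_j$ is bounded in the supremum norm, and operators in different variables commute. We have
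$$u-\Pi u=T_1\bar\partial_1u+\sum_{j\ge2}C_1u_j,\qquad u_j=C_2\cdots C_{j-1}T_j\bar\partial_ju.$$

Suppose that $|z_2|\ge1/2$. Then the first term involves only points of $D$. Next, $C_1u_j=C_1(\kappa u_j)$, where $\kappa(z_1)$ is a cutoff equal to $1$ near the unit circle and to $0$ for $|z_1|\le1/2$. So $C_1u_j$ is bounded by a constant times the supremum of $|u_j|+|\bar\partial_1u_j|$ over $\{|z_1|\ge1/2\}$. This set lies in $D$. Expanding each $C_k$ as $1-T_k\bar\partial_k$, we bound this supremum by the right side of (2). The case $|z_1|\ge1/2$ is symmetric.

Now let $(z_1,z_2,w)\in D$ with $|z_1|,|z_2|<1/2$. By convexity, some complex line in $\mathbb C^2$ passes through $(z_1,z_2)$ and misses $K_w$. Its intersection with the ball of radius $0.9$ is a disc, on whose boundary $\max(|z_1|,|z_2|)>1/2$. On this disc, $u-\Pi u$ is the sum of a holomorphic function and the Cauchy–Green transform of $\bar\partial u$. The maximum principle completes the proof. $\square$

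Fix $a\in(0,a_0)$. Call a coordinate polydisc $P=\Delta^n$ *special* if its coordinates are defined on a larger polydisc in $\Omega_{a_0}$, and $K=\overline P\cap\{\rho\ge a\}$ satisfies (1).

Every $x\in\overline\Omega_a$ is the center of a special polydisc. For interior points we take $K=\emptyset$. At a boundary point, take the $(z_1,z_2)$-plane to be complex tangent to $b\Omega_a$ and negative for the Levi form. A quadratic change of the normal coordinate then gives
$$\rho(z_1,z_2,0)=a-|z_1|^2-|z_2|^2+O(|z|^3).\tag{3}$$
Thus $\rho$ is concave in $(z_1,z_2)$ near $x$. A small polydisc which is much thinner in $w$ is special after rescaling.

We need a way to say that a construction over Artinian algebras converges. Let $\mathcal C$ be a Banach space, and suppose that a subset $\mathcal Z(A)\subset\mathcal C\otimes\mathfrak m_A$ is given for each $A$. A holomorphic germ $(\mathcal C,0)\to(\mathcal B,0)$ with values in a Banach space $\mathcal B$ acts on $\mathcal C\otimes\mathfrak m_A$ through its Taylor series.

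Consider a rule that assigns an element $f(g)\in\mathcal O(U)\otimes\mathfrak m_A$ to each $g\in\mathcal Z(A)$, for all $A$. We call it *convergent* on $U$ if, for each compact $L\subset U$, its restriction to $L$ is induced by a holomorphic germ with values in the space $\ell^\infty(L)$ of bounded functions. This is a local property on $U$. We use the same word for automorphisms and cochains, through their coordinates. The following remarks will be used repeatedly.

(C1) A bounded linear map from a subspace of a Banach space into $\ell^\infty(L)$ extends to the whole space, by the Hahn–Banach theorem at each point of $L$.

(C2) A continuous linear map from a subspace of $\mathcal O(U)$ into a Banach space extends to a bounded map on $\ell^\infty(L)$, for some compact $L\subset U$. Indeed, $\mathcal O(U)$ is a nuclear space, so the map is a norm-convergent sum of rank-one maps, and each of these extends. In particular, on any $U'\Subset U$ a convergent rule is induced by a germ with values in the *bounded holomorphic* functions on $U'$.

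(C3) Composition, inversion and changes of chart preserve convergence. This follows from (C2), since near the identity these operations are holomorphic maps between spaces of bounded holomorphic maps, once the domain is shrunk.

**Proposition 2.3.** *Let $\{U_\beta\}$ be a finite covering of $\Omega_{a_1}$ by coordinate sets, where $a<a_1<a_0$. Let $\mathcal C$ be the space of bounded holomorphic 1-cochains on this covering, and let $\mathcal Z(A)$ be the set of cocycles in $\mathcal C\otimes\mathfrak m_A$. For each $g\in\mathcal Z(A)$, extend the corresponding deformation to $\Omega_{a_0}$ by (D1).*

*Then over any special polydisc $P$ these deformations have trivializations $h(g)$ whose components $h_\beta(g)$ are convergent on $U_\beta\cap P\cap\Omega_a$.*

**Proof.** We work in the coordinates $z$ of $P$ and put $D=P\cap\Omega_a$. Choose $\chi_\beta\in C_0^\infty(U_\beta)$ with sum $1$ near $\overline D$.

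The extended deformation has a trivialization $h^0$ over a larger polydisc. Consider the trivializations $h=h^0\circ(z+c)$, where $c$ is holomorphic on $P$ and smooth on $\overline P$. Write $h_\beta=z+c_\beta$ and put
$$v=\sum\chi_\beta c_\beta\in C^\infty(\overline P)^n\otimes\mathfrak m_A.$$
If we add to $c$ a term $c'$ with coefficients in $\mathfrak m_A^k$, then $\Pi v$ changes by $c'$ modulo $\mathfrak m_A^{k+1}$. By induction on $k$, we can choose $c$ so that $\Pi v=0$. We show that this choice is convergent.

For $z\in D\cap U_\beta$ we have
$$v(z)=\sum_\gamma\chi_\gamma(z)\big[g_{\gamma\beta}(z+c_\beta(z))-z\big].$$
The implicit function theorem solves this equation in the form
$$c_\beta(z)=b_\beta(g,v(z),z),\qquad b_\beta(0,v,z)=v.\tag{4}$$
Here $b_\beta$ is holomorphic and bounded in $(g,v)$ near $(0,0)\in\mathcal C\times\mathbb C^n$, uniformly for $z$ in compact subsets of $U_\beta\cap\overline D$.

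Since the $c_\beta$ are holomorphic, for $J\neq\emptyset$ we obtain on $D$
$$\bar\partial^Jv=\sum_\beta(\bar\partial^J\chi_\beta)\,b_\beta(g,v,\cdot)=:\Psi_J(g,v).$$
Each $\Psi_J$ is a holomorphic germ $\mathcal C\times\ell^\infty(D)^n\to\ell^\infty(D)^n$. Moreover $\Psi_J(0,v)=0$, because $\sum\chi_\beta=1$.

By Lemma 2.2 and (C1), there is a bounded operator $Q:\bigoplus_{J\neq\emptyset}\ell^\infty(D)\to\ell^\infty(D)$ such that $u-\Pi u=Q((\bar\partial^Ju)_J)$ on $D$, for all $u\in C^\infty(\overline P)$. Therefore
$$v=Q\,\Psi(g,v).$$
By the implicit function theorem, this equation has a holomorphic solution $v(g)$ near $0\in\mathcal C$. Over $A$ its solution is unique, by induction on the powers of $\mathfrak m_A$. So the $v$ chosen above is induced by this germ, and (4) finishes the proof. $\square$

## 3. From local trivializations to the Kuranishi family.

We first choose coverings. Take finitely many special polydiscs $P_\alpha$ such that smaller concentric polydiscs $P'_\alpha\Subset P_\alpha$ cover $\overline\Omega_a$.

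Every $x\in P_\alpha\cap P_\beta\cap\overline\Omega_a$ has a neighborhood $O$ such that, for some compact set $L\subset P_\alpha\cap P_\beta\cap\Omega_a$,
$$\sup_O|f|\le\sup_L|f|\qquad\text{for all }f\in\mathcal O(P_\alpha\cap P_\beta).\tag{5}$$
This is clear for $x\in\Omega_a$. If $x\in b\Omega_a$, then by (3) a small analytic disc centered at $x$ has its boundary in $\Omega_a$. The same is true of its small translates, so (5) follows from the maximum principle.

By compactness, there is $b\in(a,a_0)$ such that the $P_\alpha'$ cover $\overline\Omega_b$, and each set $\overline{P'_\alpha}\cap\overline{P'_\beta}\cap\overline\Omega_b$ is covered by such neighborhoods $O$. Choose $a<a_1<a_2<a_3=b$ and polydiscs $P^1_\alpha\Subset P^2_\alpha\Subset P^3_\alpha=P'_\alpha$, with the $P_\alpha^1$ still covering $\overline\Omega_b$. Put
$$\mathfrak U^0=\{P^1_\alpha\cap\Omega_a\},\qquad\mathfrak U^j=\{P^j_\alpha\cap\Omega_{a_j}\}\quad(j=1,2,3).$$

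We take $\mathcal C$ and $\mathcal Z(A)$ as in Proposition 2.3, for the covering $\mathfrak U^1$. Cochains are written in the chart given by their first index. A 0-cochain $\eta$ acts on cocycles by $(\eta\cdot g)_{\alpha\beta}=\eta_\alpha\circ g_{\alpha\beta}\circ\eta_\beta^{-1}$. The linearization of this action is the coboundary $(\varrho c)_{\alpha\beta}=c_\alpha-c_\beta$.

Let $C^r(\mathfrak U^j)$ and $Z^1(\mathfrak U^j)$ be the Fréchet spaces of cochains and of linear cocycles with values in $\Theta$. Čech cohomology in degree one injects into sheaf cohomology. Every class extends to $\Omega_{a_0}$, and hence vanishes on each Stein set $P_\alpha$. It follows that
$$Z^1(\mathfrak U^j)/\varrho\, C^0(\mathfrak U^j)\cong H^1(\mathbf M,T')\qquad(j=0,\dots,3).$$
Fix a complement $H\subset Z^1(\mathfrak U^3)$ of the coboundaries. Put $H^0=H^0(\Omega_{a_0},\Theta)$; this is the kernel of $\varrho$ on each $C^0(\mathfrak U^j)$. Fix a continuous projection $\pi_0:C^0(\mathfrak U^0)\to H^0$.

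**Proposition 3.1.** *There exist convergent rules assigning to $g\in\mathcal Z(A)$ a cocycle $R(g)$ on $\mathfrak U^2$ and a 0-cochain $\omega(g)$ on $\mathfrak U^0$, such that:*

(i) *$R(g)=\omega(g)\cdot g$ on $\mathfrak U^0$;*

(ii) *$\pi_0$ annihilates the coordinates of $\omega(g)$;*

(iii) *the linearization $R'$ sends a linear cocycle $c\in\mathcal C$ to the element of $H$ cohomologous to $c$.*

**Proof.** Let $h^\alpha$ be the trivialization over $P_\alpha$ given by Proposition 2.3. We use the same extension to $\Omega_{a_0}$ for all $\alpha$. The transitions $G_{\alpha\beta}=(h^\alpha)^{-1}\circ h^\beta$ form a cocycle on $\{P_\alpha\}$. By (C3) they are convergent on $P_\alpha\cap P_\beta\cap\Omega_a$. By (5) and (C1) they are then convergent on $\mathfrak U^3$. On $\mathfrak U^0$ we have $G=\omega^0\cdot g$, where $\omega^0_\alpha=(h^\alpha_\alpha)^{-1}$ is convergent.

The continuous surjection $C^0(\mathfrak U^3)\oplus H\to Z^1(\mathfrak U^3)$ has finite-dimensional kernel. So there is a continuous linear map $\kappa:Z^1(\mathfrak U^3)\to C^0(\mathfrak U^3)$ with $c-\varrho\kappa c\in H$. Restrict its values to $\mathfrak U^2$, where they are bounded, and extend it to all 1-cochains by (C2).

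For $\xi\in H^0\otimes\mathfrak m_A$, let $\eta$ be the 0-cochain on $\mathfrak U^2$ with coordinates $\xi-\kappa G$. The equation $\pi_0(\eta\circ\omega^0)=0$ is given by a holomorphic germ in $(g,\xi)$, whose $\xi$-derivative at the origin is the identity. It therefore determines $\xi$ as a holomorphic germ in $g$.

Put $R=\eta\cdot G$ and $\omega=\eta\circ\omega^0$. Then (i) and (ii) hold. Property (iii) holds because $R'c=G'c-\varrho\kappa G'c$ and $G'c$ is cohomologous to $c$. $\square$

We now define
$$\mathcal K(A)=\{g\in\mathcal Z(A):\ R(g)=g\text{ on }\mathfrak U^1,\ \ \omega(g)=\mathrm{id}\}.$$

**Proposition 3.2.** (i) *There exist a holomorphic germ $g:(H,0)\to(\mathcal C,0)$, whose derivative at $0$ is the restriction map, and an ideal $\mathcal I\subset\mathfrak m^2$, such that $t\mapsto g(t)$ is a bijection from the $A$-points onto $\mathcal K(A)$, for every $A$.*

(ii) *Let $A'\to A$ be a small extension. If the deformation defined by $g\in\mathcal K(A)$ lifts to $A'$ near $\mathbf M$, then $g$ lifts to $\mathcal K(A')$.*

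**Proof.** (i) By (C2), $R$ is induced by a germ with values in the bounded cochains on a covering lying between $\mathfrak U^1$ and $\mathfrak U^2$. Restricting to $\mathfrak U^1$, we get a germ $\widehat R:\mathcal C\to\mathcal C$. Its derivative is compact, by Montel's theorem.

Thus $g-\widehat R(g)$ has Fredholm derivative. By the implicit function theorem, the equation $g=\widehat R(g)$ defines an analytic subspace of a finite-dimensional submanifold of $\mathcal C$. The cocycle condition and the condition $\omega(g)=\mathrm{id}$, evaluated at each point, add further scalar holomorphic equations. So $\mathcal K$ is the functor of points of a finite-dimensional analytic germ.

The Zariski tangent space of this germ consists of the linear cocycles $c$ with $R'c=c$ and $\omega'c=0$. These lie in $H$. Conversely, let $c\in H$. Then $R'c=c$, so $\varrho\,\omega'c=0$ by Proposition 3.1(i), and $\omega'c=0$ by Proposition 3.1(ii). Hence the tangent space is $H$, and a minimal embedding of the germ gives (i).

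(ii) The cocycle $R(g)$ extends $g$ to $\mathfrak U^2$. By (D2), its deformation of $\Omega_{a_2}$ lifts to $A'$. By (D1), the lifting is trivial on each member of $\mathfrak U^2$. Since automorphisms lift on coordinate sets, it is given by a cocycle reducing to $R(g)$. Let $\psi\in\mathcal Z(A')$ be the restriction of this cocycle to $\mathfrak U^1$. Put $\widetilde\psi=R(\psi)|_{\mathfrak U^1}$.

Both $\psi$ and $\widetilde\psi$ reduce to $g$, so their difference is a linear cocycle with coefficients in $\mathfrak j$. The coordinates of $\omega(\psi)$ also have coefficients in $\mathfrak j$, and $\widetilde\psi-\psi=\varrho\,\omega(\psi)$ on $\mathfrak U^0$. Hence the cohomology class of $\widetilde\psi-\psi$ is zero, and on $\mathfrak U^1$
$$R(\widetilde\psi)=R(\psi)+R'(\widetilde\psi-\psi)=R(\psi)=\widetilde\psi.$$
The coordinates of $\omega(\widetilde\psi)$ have coefficients in $\mathfrak j$, and by this equality they are annihilated by $\varrho$. So they lie in $H^0\otimes\mathfrak j$, and they vanish by Proposition 3.1(ii). Thus $\widetilde\psi\in\mathcal K(A')$. $\square$

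**Proof of Theorem 3.** Put $W=\Omega_a$. Take cutoff functions $\chi_\beta$, compactly supported in the members of $\mathfrak U^1$, with sum $1$ near $\overline W$. Let $z_\beta$ be the coordinates of $P_\beta$. For $x$ near $\operatorname{supp}\chi_\alpha\cap\overline W$ and small $t$, define the point $y=y_\alpha(t,x)$ near $x$ by the equation
$$\sum_\beta\chi_\beta(x)\,(dz_\beta)_x^{-1}\big[z_\beta\big(g_{\beta\alpha}(t)(y)\big)-z_\beta(x)\big]=0\quad\text{in }T'_x(\mathbf G).$$
This equation is holomorphic in $(t,y)$. Its $y$-derivative at $t=0$, $y=x$ is the identity. So $y_\alpha$ is smooth, is holomorphic in $t$, and satisfies $y_\alpha(0,x)=x$.

Put
$$\varphi_\alpha=-(\partial_xy_\alpha)^{-1}\bar\partial_xy_\alpha,\qquad\varphi=\sum\chi_\alpha\varphi_\alpha.$$
Each $\varphi_\alpha(t)$ is integrable, since the components of $y_\alpha$ are holomorphic coordinates for it.

At an $A$-point, $g(t)$ is a cocycle. Uniqueness of the solution then gives $y_\beta=g_{\beta\alpha}(t)\circ y_\alpha$, and hence $\varphi=\varphi_\alpha=\varphi_\beta$. So $N(t)=0$ at every $A$-point, and $\varphi(t)$ defines the same deformation as $g(t)$.

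Taking $A=\mathbb C\{t\}/(\mathcal I+\mathfrak m^k)$ for all $k$, we obtain (K2) from Krull's intersection theorem. The dual numbers give (K1), and Proposition 3.2(ii) gives (K3). $\square$

The next proposition is the form in which (K3) enters the iteration.

**Proposition 3.3.** *Let $\varphi$ and $\mathcal I\subset\mathfrak m^2$ satisfy* (K2) *and* (K3), *and let $f_1,\dots,f_p$ be a minimal set of generators of $\mathcal I$. Then, after shrinking $B$,*
$$N(t)=\sum_{i=1}^pf_i(t)N_i(t),\tag{6}$$
*where the forms $N_i$ are smooth on $W\times B$ and holomorphic in $t$. The forms $n_i^0=N_i(0)|_{\mathbf M}$ are $\bar\partial_{\mathbf M}$-closed, and their classes in $H^2(\mathbf M,T')$ are linearly independent.*

**Proof.** We use Cartan's division theorem with bounds ([GR], II.D). It gives a small closed polydisc such that every function $u$ holomorphic near it, with germ in $\mathcal I$, has the form $\sum q_if_i$ with $\sup|q_i|\le C\sup|u|$. The holomorphic solution $(q_i)$ of least $L^2$-norm depends linearly and continuously on $u$. Applying this operator to the coefficients of $N$ in local frames, and patching with a partition of unity, we get (6).

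The $f_i$ form a basis of $\mathcal I/\mathfrak m\mathcal I$. Reducing the Bianchi identity $\bar\partial N+[\varphi,N]=0$ modulo $\mathfrak m\mathcal I$, we see that $\bar\partial N_i(0)=0$.

Suppose that $\sum c_in_i^0$ is exact for some $c\ne0$. By Proposition 2.1, $\sum c_iN_i(0)=\bar\partial\psi$ near $\mathbf M$, for some form $\psi$. Let $\mathcal I_c$ be the kernel of the functional on $\mathcal I$ that vanishes on $\mathfrak m\mathcal I$ and sends $f_i$ to $c_i$. By the Artin–Rees lemma, choose $k$ with $\mathfrak m^k\cap\mathcal I\subset\mathfrak m\mathcal I$. Then
$$A'=\mathbb C\{t\}/(\mathcal I_c+\mathfrak m^k)\longrightarrow A=\mathbb C\{t\}/(\mathcal I+\mathfrak m^k)$$
is a small extension. Its kernel is spanned by an element $\epsilon\ne0$ such that $f_i=c_i\epsilon$ in $A'$.

The form $\varphi(t)-\epsilon\psi$ is integrable over $A'$ near $\mathbf M$. By (K3), there is $\tau\in\mathbb C^h$ such that $f_i(t+\epsilon\tau)=0$ in $A'$ for all $i$. But $f_i\in\mathfrak m^2$, so $f_i(t+\epsilon\tau)=f_i(t)=c_i\epsilon$. This is a contradiction. $\square$

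In sections 4–6, $\varphi$ and $\mathcal I\subset\mathfrak m^2$ are *any* data satisfying (K1)–(K3). We put $f=(f_1,\dots,f_p)$, and let $S\subset B$ be the subspace defined by $f$.

## 4. Deformations of CR structures.

For a section $Z$ of $V$ put $Z_\mu=Z+\mu Z$. Let $p_\mu$ be the projection onto $E$ along $V_\mu$. The integrability condition is $\Phi(\mu)=0$, where
$$\Phi(\mu)(Z,Z')=p_\mu[Z_\mu,Z'_\mu].$$
The value of $\Phi(\mu)$ at a point is a polynomial in the 1-jet of $\mu$.

For a section $v$ of $E$, put $(D_\mu v)(Z)=p_\mu[Z_\mu,v]$. On $E$-valued 1-forms, let $D_\mu$ be the derivative of $\Phi$ at $\mu$. Explicitly,
$$(D_\mu e)(Z,Z')=p_\mu[Z_\mu,eZ']-p_\mu[Z'_\mu,eZ]-e\big(p_V[Z_\mu,Z'_\mu]\big),$$
where $p_V$ is the projection onto $V$ along $E$. If $\mu$ is a CR structure, the Jacobi identity gives $D_\mu D_\mu v=0$. For $\mu=0$ we have $D_0=\bar\partial_{\mathbf M}$.

We fix metrics on $V$ and $E$ and a volume density on $\mathbf M$, all independent of $\mu$. We denote the $L^2$-norm by $\|\cdot\|$ and Sobolev norms by $\|\cdot\|_s$.

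For a fixed structure the next estimate is well known (see [HN], [SW]). We recall the proof because we need uniformity while the characteristic variety moves.

**Lemma 4.1.** *There exist $l_0,\delta_0,C$ such that, for $|\mu|_{l_0}<\delta_0$ and all smooth sections $v$ and 1-forms $e$,*
$$\|v\|_{1/2}\le C(\|D_\mu v\|+\|v\|),\qquad\|e\|_{1/2}\le C(\|D_\mu e\|+\|D_\mu^*e\|+\|e\|).$$

**Proof.** Take a local orthonormal frame $Z_j$ of $V$ and put $L_j=(Z_j)_\mu$. Up to terms of order zero, the operators act separately on the components of $E$. For forms supported in the domain of the frame, integration by parts gives
$$\sum_{j<k}\|L_je_k-L_ke_j\|^2+\Big\|\sum_jL_j^*e_j\Big\|^2=\sum_{j,k}\|L_je_k\|^2+\sum_{j,k}([L_k,L_j^*]e_j,e_k).\tag{7}$$

Let $\xi\neq0$ be a real covector annihilating $V$. For $\mu=0$, the matrix of principal symbols of the operators $[L_k,L_j^*]$ at $\xi$ is a Levi matrix. Choose the frame so that this matrix is diagonal, with entries $\lambda_j$. The set $J=\{j:\lambda_j<0\}$ has at least two elements.

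For $j\in J$ we use the inequality $\|L_je_k\|^2\ge-([L_j,L_j^*]e_k,e_k)$. This bounds (7) from below by the quadratic form of a first order operator. For $\mu=0$, the symbol of this operator at $\xi$ is diagonal, with entries
$$\lambda_k+\sum_{j\in J}|\lambda_j|>0.$$
The symbol remains uniformly positive on a fixed conic neighborhood of $\xi$, for all small $\mu$. Gårding's inequality now gives the estimate for forms microlocalized to this neighborhood. For sections the same argument applies, with symbol $\sum_{j\in J}|\lambda_j|$.

Near any other covector the systems are elliptic, uniformly for small $\mu$. We conclude with a finite microlocal partition of unity independent of $\mu$. Its commutators with $D_\mu$ and $D_\mu^*$ are bounded in $L^2$. All the constants depend on finitely many derivatives of $\mu$. $\square$

By [KN], the corresponding Laplacians in degrees $0$ and $1$ are hypoelliptic. Moreover,
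$$\|v\|_{s+1}\le C_s(\|D_\mu^*D_\mu v\|_s+\|v\|),\tag{8}$$
where $C_s$ depends only on a bound for finitely many derivatives of $\mu$. Let $\mathcal H^0$ and $\mathcal H^1$ be the harmonic spaces for $\mu=0$. They are finite-dimensional, they consist of smooth forms, and $\mathcal H^r\cong H^r(\mathbf M,T')$.

**Proposition 4.2.** *After decreasing $\delta_0$, the following hold for $|\mu|_{l_0}<\delta_0$.*

(i) *$\|v\|\le C\|D_\mu v\|$ for smooth $v\perp\mathcal H^0$.*

(ii) *For each smooth 1-form $e$ there is a unique smooth section $P_\mu e\perp\mathcal H^0$ with $D^*_\mu(e-D_\mu P_\mu e)\in\mathcal H^0$. It depends continuously on $(\mu,e)$ in $C^\infty$, and*
$$\|P_\mu e\|\le C\|e\|,\qquad\|P_\mu e\|_s\le C_s\|e\|_s\quad(s\in\mathbb N).$$

(iii) *If $r$ is a smooth 1-form with $D_\mu^*r\in\mathcal H^0$ and $r\perp\mathcal H^1$, then for all $c\in\mathbb C^p$*
$$\|r\|+|c|\le C\Big\|D_\mu r-\sum c_in_i^0\Big\|.\tag{9}$$

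**Proof.** Suppose that (iii) fails. Then there are $\mu_j\to0$ in $C^{l_0}$ and pairs $(r_j,c^j)$ as in (iii), with $\|r_j\|+|c^j|=1$, for which the right side of (9) tends to $0$. For $v\in\mathcal H^0$ we have $(D_{\mu_j}^*r_j,v)=(r_j,D_{\mu_j}v)\to0$. Hence $D_{\mu_j}^*r_j\to0$.

By Lemma 4.1 and Rellich's theorem, a subsequence converges in $L^2\times\mathbb C^p$ to a pair $(r,c)\neq0$ with
$$D_0r=\sum c_in_i^0,\qquad D_0^*r=0,\qquad r\perp\mathcal H^1.$$
By hypoellipticity, $r$ is smooth. Proposition 3.3 then gives $c=0$. So $r$ is harmonic, and hence $r=0$, a contradiction. The same compactness argument proves (i).

For (ii), minimize $\|e-D_\mu v\|$ over the completion of the smooth sections $v\perp\mathcal H^0$ in the norm $\|D_\mu v\|$. The minimizer satisfies $\|v\|\le C\|D_\mu v\|\le C\|e\|$. It also satisfies $D_\mu^*D_\mu v=D_\mu^*e-v_0$, where $v_0\in\mathcal H^0$. Pairing with $\mathcal H^0$ shows that $\|v_0\|\le C\|e\|$. Hypoellipticity and (8) give smoothness and the Sobolev estimates. Uniqueness follows from (i). Continuity follows from these bounds, Rellich's theorem and uniqueness. $\square$

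## 5. Families of embeddings.

For a section $u$ of $E\cong T'(\mathbf G)|_{\mathbf M}$, put $F_u(x)=\exp_x(u(x)+\overline{u(x)})$, using a Riemannian metric on $\mathbf G$. The maps $F_u$ with $|u|_1$ small are exactly the embeddings $C^1$-close to the inclusion.

The $T'(\mathbf G)$-valued form $\theta_t=\pi'-\varphi(t)\pi''$ has as its kernel the bundle $T''_t$ of $(0,1)$-vectors of $\varphi(t)$. For small $|u|_1$ and $|t|$, the form $F_u^*\theta_t$ is an isomorphism on $E$. Its kernel is therefore a graph $V_\nu$, with
$$\nu=\nu(u,t).$$
This is the almost CR structure induced by $F_u$ from $\varphi(t)$.

The value of $\nu$ at $x$ is a smooth function of $t$ and of the 1-jet of $u$ at $x$, and it is holomorphic in $t$. We have $\nu(0,0)=0$ and $\partial_t\nu(0,0)=\varphi'(0)|_{V}$.

**Lemma 5.1.** *The following identities hold:*
$$\Phi(\nu(u,t))=\sum f_i(t)\,n_i(u,t),\tag{10}$$
$$\partial_u\nu(u,t)\,w=-D_\nu\big(\Lambda(u,t)w\big)+\sum f_i(t)\,b_i(u,t)w.\tag{11}$$
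*Here $n_i$ are 2-forms, holomorphic in $t$, and $\Lambda$, $b_i$ are real-linear bundle maps. All of them depend smoothly on $t$ and on the 1-jet of $u$. Moreover $n_i(0,0)=n_i^0$ and $\Lambda(0,0)=\mathrm{id}$.*

**Proof.** Write $F=F_u$, and regard $\theta=\theta_t$ as a $\mathbb C^n$-valued form in local holomorphic coordinates. For $X,X'\in T''_t$,
$$-d\theta(X,X')=N(t)(\pi''X,\pi''X').\tag{12}$$
Since $F^*\theta$ annihilates $V_\nu$, we have
$$F^*\theta\big([Z_\nu,Z'_\nu]\big)=-d\theta(F_*Z_\nu,F_*Z'_\nu).$$
Applying $(F^*\theta|_E)^{-1}$ and using (12) and (6), we obtain (10).

Now vary $u$ in the direction $w$. Let $Y$ be the resulting variation of $F$, and let $\dot\nu$ be the variation of $\nu$. Decompose $Y=F_*v+Y''$, with $v\in E$ and $Y''\in T_t''$. This defines $v=\Lambda w$. Differentiating the identity $F^*\theta(Z_\nu)=0$ by Cartan's formula, we get
$$F^*\theta(\dot\nu Z)+Z_\nu\big(\theta(Y)\big)+d\theta(Y,F_*Z_\nu)=0.$$
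Since $\theta(Y)=F^*\theta(v)$, we also have
$$d\theta(F_*v,F_*Z_\nu)=-Z_\nu\big(\theta(Y)\big)+F^*\theta\big([Z_\nu,v]\big).$$
Therefore
$$F^*\theta\big(\dot\nu Z+[Z_\nu,v]\big)=-d\theta(Y'',F_*Z_\nu).$$
Together with (12) and (6), this gives (11). $\square$

Now fix a small CR structure $\mu$. We want to solve the system
$$\nu(u,t)=\mu,\qquad f(t)=0.\tag{13}$$
Given an approximate solution $(u,t)$, put
$$e=\nu(u,t)-\mu,\qquad\Gamma=\partial_t\nu(u,t).$$
We define corrections $\tau\in\mathbb C^h$ and $w$ by
$$v=P_\mu(e+\Gamma\tau),\qquad r=e+\Gamma\tau-D_\mu v\ \perp\ \mathcal H^1,\qquad w=\Lambda(u,t)^{-1}v.\tag{14}$$

The orthogonality condition in (14) determines $\tau$. Indeed, for $k\in\mathcal H^1$ and any 1-form $e'$,
$$|(D_\mu P_\mu e',k)|=|(P_\mu e',D_\mu^*k)|\le C|\mu|_1\|e'\|\,\|k\|.$$
So, when $|\mu|_{l_0}$, $|u|_1$ and $|t|$ are small, the linear system for $\tau$ is a small perturbation of the isomorphism in (K1). It follows that
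$$|\tau|+\|v\|+\|w\|\le C\|e\|.\tag{15}$$

The next proposition shows that this one correction improves both equations in (13).

**Proposition 5.2.** *Let $\mu$ be a CR structure, and let $|\mu|_{l_0}$, $|u|_2$ and $|t|$ be sufficiently small. Let $\widetilde w$ be a smooth section of $E$, and suppose that*
$$q:=|e|_1+|f(t)|+|\tau|+|v|_1+|w|_1+|\widetilde w|_1$$
*is sufficiently small. Then*
$$\|\nu(u+\widetilde w,t+\tau)-\mu\|+|f(t+\tau)|\le C\big(q^2+\|w-\widetilde w\|_1\big).\tag{16}$$

**Proof.** All error terms are measured in $L^2$. Put $c=f(t)+f'(t)\tau$.

Since $\Phi(\mu)=0$, Taylor's formula and (10) give
$$D_\mu e=\Phi(\nu)+O(q^2)=\sum f_i(t)\,n_i(u,t)+O(q^2).$$
Differentiating (10) in $t$ in the direction $\tau$ gives
$$D_\nu(\Gamma\tau)=\sum\big(f_i'(t)\tau\big)\,n_i(u,t)+O(|f(t)|\,|\tau|).$$
Replacing $D_\nu$ by $D_\mu$ here costs $O(|e|_1|\tau|)$. Since $D_\mu D_\mu v=0$, adding the two relations yields
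$$D_\mu r=\sum c_i\,n_i(u,t)+O(q^2).$$

By (14), the form $r$ satisfies the hypotheses of Proposition 4.2(iii). The forms $n_i(u,t)-n_i^0$ are small, so their contribution can be absorbed into the left side of (9). We obtain
$$\|r\|+|c|\le Cq^2.$$

By (11), $\partial_u\nu(u,t)w=-D_\mu v+O(q^2)$. Taylor's formula now gives
$$\nu(u+\widetilde w,t+\tau)-\mu=r+O\big(q^2+\|w-\widetilde w\|_1\big),\qquad f(t+\tau)=c+O(q^2).$$
This proves (16). $\square$

## 6. Proof of Theorem 1.

Fix an integer $\sigma>\frac12\dim\mathbf M+2$, so that $|\cdot|_2\le C\|\cdot\|_\sigma$. Fix smoothing operators $\mathsf S_\lambda$, $\lambda\ge1$, satisfying
$$\|\mathsf S_\lambda w\|_{s}\le C_s\|w\|_s,\qquad\|\mathsf S_\lambda w\|_{s+1}\le C_s\lambda\|w\|_s,\qquad\|w-\mathsf S_\lambda w\|_1\le C_s\lambda^{1-s}\|w\|_s\quad(s\ge1).$$
Put $\lambda_{j+1}=\lambda_j^{3/2}$. Starting from $u_0=0$ and $t_0=0$, define
$$u_{j+1}=u_j+\mathsf S_{\lambda_j}w_j,\qquad t_{j+1}=t_j+\tau_j,$$
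where $e_j,\tau_j,v_j,w_j$ are obtained from $(u_j,t_j)$ by (14).

**Proposition 6.1.** *There exist $\lambda_0,l,\delta$ such that, for every CR structure $\mu$ with $|\mu|_l<\delta$, the sequence $(u_j,t_j)$ is defined and converges in $C^\infty\times\mathbb C^h$ to a solution of (13). The limit depends continuously on $\mu$.*

**Proof.** Choose $l\ge \max(l_0,10\sigma)$ so large that the constants $C_s$ in Proposition 4.2 are uniform for $s\le10\sigma$ and $|\mu|_l<\delta_0$. We prove by induction that
$$\|e_j\|+|f(t_j)|\le\lambda_j^{-12},\qquad1+\|u_j\|_{10\sigma+1}\le\lambda_j^3,\qquad\|u_j\|_\sigma+|t_j|\le\sum_{i<j}\lambda_i^{-9}.\tag{17}$$
The constants $C$ below do not depend on $j$, $\lambda_0$ or $\mu$. We take $\lambda_0$ large, and then $\delta$ so small that (17) holds for $j=0$. The last inequality in (17) keeps $|u_j|_2$ and $|t_j|$ in the range required in section 5.

We use Moser's estimates for products and compositions [M]. Since $\nu$, $\Gamma$ and $\Lambda^{-1}$ are smooth functions of the 1-jet of $u$, these estimates, together with (15) and Proposition 4.2(ii), give
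$$\|e_j\|_s+\|v_j\|_s\le C_s(1+\|u_j\|_{s+1}),\qquad\|w_j\|_s\le C_s(1+|v_j|_0)(1+\|u_j\|_{s+1}).\tag{18}$$

Assume (17) for $j$, and write $\lambda=\lambda_j$. By (15),
$$|\tau_j|+\|v_j\|+\|w_j\|\le C\lambda^{-12}.$$
We apply the interpolation inequality $\|x\|_\sigma\le C\|x\|^{9/10}\|x\|_{10\sigma}^{1/10}$, first to $e_j$ and $v_j$. This bounds $|v_j|_0$, so that $\|w_j\|_{10\sigma}\le C\lambda^3$ by (18). We then apply it to $w_j$. The result is
$$\|e_j\|_\sigma+\|v_j\|_\sigma+\|w_j\|_\sigma\le C\lambda^{-10}.$$

Proposition 5.2, with $\widetilde w=\mathsf S_\lambda w_j$, now gives
$$\|e_{j+1}\|+|f(t_{j+1})|\le C\big(\lambda^{-20}+\lambda^{4-10\sigma}\big)\le\lambda^{-18}=\lambda_{j+1}^{-12}.$$
In addition,
$$1+\|u_{j+1}\|_{10\sigma+1}\le C\lambda^4\le\lambda_{j+1}^3,\qquad\|\mathsf S_\lambda w_j\|_\sigma+|\tau_j|\le C\lambda^{-10}\le\lambda^{-9}.$$
This proves (17) for $j+1$.

It remains to prove convergence in all norms. Let $s\ge 1$ be any integer, and let $\mu$ range over a $C^\infty$-bounded set of CR structures with $|\mu|_l<\delta$. By (18),
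$$1+\|u_{j+1}\|_{10s+1}\le C_s\lambda_j\,(1+\|u_j\|_{10s+1}).$$
Once $\lambda_j^{1/2}\ge C_s$, the ratio $\lambda_j^{-3}(1+\|u_j\|_{10s+1})$ no longer increases, so it is bounded. Using (18) and interpolation as above, we get $\|w_j\|_s\le C_s'\lambda_j^{-10}$.

Hence $(u_j,t_j)$ converges in $C^\infty\times\mathbb C^h$, uniformly for $\mu$ in bounded sets. By (17), the limit solves (13). Each iterate depends continuously on $\mu$, by Proposition 4.2(ii). Therefore so does the limit. $\square$

We can now finish the proof of Theorem 1. Take the family given by Theorem 3, and identify $\mathbb C^h$ with $H^1(\mathbf M,T')$ by (K1). Statement (a) follows from (6) and the Newlander–Nirenberg theorem.

For (b), let $(u,t)$ be the limit in Proposition 6.1, and put $F_\mu=F_u$ and $s(\mu)=t$. Equations (13) say that $s(\mu)\in S$ and that $F_\mu$ induces $V_\mu$ from $\mathbf G_{s(\mu)}$. For $\mu=0$ all the iterates vanish.

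For (c), consider a small extension $A'\to A$, and a deformation of the germ over $A'$ whose reduction is identified with the deformation given by an $A$-point $t$. By (K3), $t$ lifts to an $A'$-point. The two liftings of the deformation differ by an element of $H^1(\mathbf M,T')\otimes\mathfrak j$. By (K1) and the inclusion $\mathcal I\subset\mathfrak m^2$, we can remove this difference by changing the lift of $t$. Together with (K1), this is semi-universality.

Semi-universality determines the completed local ring of $S$ [Sch]. By Artin's approximation theorem [Ar], it therefore determines the germ $(S,0)$. $\square$

## 7. Stability and examples.

**Proof of Theorem 2.** If $\dim_0S=0$, then $s(\mu)=0$ for $\mu$ near $0$, and stability follows from Theorem 1(b).

Conversely, suppose that the embedding is stable and that $\dim_0S>0$. Choose a holomorphic curve in $S$,
$$s(\zeta)=\zeta^k\tau+O(\zeta^{k+1}),\qquad\tau\neq0.$$
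By (10), the forms $\nu(0,s(\zeta))$ are CR structures. Take nonzero $\zeta_j\to0$. Stability gives sections $u_j\to0$ in $C^\infty$ with
$$\nu(u_j,0)=\nu(0,s(\zeta_j)).$$

We may assume that $u_j\perp\mathcal H^0$. Indeed, each $\xi\in\mathcal H^0$ extends holomorphically near $\mathbf M$. Composing $F_{u_j}$ with the time-one flow of $\xi+\bar\xi$, for small $\xi$, does not change the induced structure. The finite-dimensional inverse function theorem gives $\xi_j\to0$ for which the new $u_j$ is orthogonal to $\mathcal H^0$.

By interpolation, $|u_j|_1^2\le C\|u_j\|\,\|u_j\|_{2\sigma}=o(\|u_j\|)$. Hence (11) gives, in $L^2$,
$$-D_0u_j+o(\|u_j\|)=\zeta_j^k\,\varphi'(0)\tau|_V+O(|\zeta_j|^{k+1}).$$
By Proposition 4.2(i), $\|u_j\|=O(|\zeta_j|^k)$. Divide by $\zeta_j^k$, project onto $\mathcal H^1$, and let $j\to\infty$. We find that the class of $\varphi'(0)\tau|_V$ is zero, which contradicts (K1). $\square$

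**Proof of Corollary 1.** By Theorem 1(b), $\mu=\nu(u(\mu),s(\mu))$, where $u(\mu)$ and $s(\mu)$ are continuous and vanish at $\mu=0$. By (10), $\nu(u,s)$ is a CR structure for all small $u$ and all small $s\in S$. Analytic sets are locally contractible. Contracting $s$ within $S$ and $u$ linearly, we contract a small neighborhood of $0$ inside any prescribed one. $\square$

**Proof of Corollary 2.** The manifold $\mathbf G\setminus\mathbf M$ is $(n-2)$-complete. By [AG], $H^r_c(\mathbf G\setminus\mathbf M,\Theta)=0$ for $r\le2$. The exact sequence of the pair and Proposition 2.1 then show that $H^r(\mathbf G,\Theta)\to H^r(\mathbf M,T')$ is bijective for $r\le1$ and injective for $r=2$.

The Kuranishi family of $\mathbf G$ is semi-universal over Artinian algebras ([Ku1], [GM]). So it satisfies (K1)–(K3). Proposition 3.3 and sections 4–6 apply to any such family. $\square$

**Examples.** Let $Q=\{|z'|=|z''|\}\subset\mathbb{CP}^{2k+1}$, where $z',z''\in\mathbb C^{k+1}$. Its Levi form has signature $(k,k)$. On the side $|z''|<|z'|$, the exhaustion function $-\log(1-|z''|^2/|z'|^2)$ is strictly plurisubharmonic on the $(k+1)$-dimensional fibers of the projection to $[z']$. The other side is symmetric.

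1. Let $\mathbf G\subset\mathbb{CP}^{2k+1}$ be a projective manifold of codimension at most $k-2$, transversal to $Q$. Then $\mathbf M=\mathbf G\cap Q$ satisfies the hypotheses of Corollary 2. Thus the CR structures near $\mathbf M$, taken up to motions of $\mathbf M$, have the same Kuranishi space as $\mathbf G$. This applies, for instance, to smooth hypersurfaces of any degree in $\mathbb{CP}^7$ transversal to $Q$.

2. Let $k=2$, and let $Y$ be a compact connected complex manifold with $H^1(Y,\mathcal O)=0$. Corollary 2 applies to $Y\times Q\subset Y\times\mathbb{CP}^5$. By the Künneth formula, $S$ is the Kuranishi space of $Y$. If $Y$ is one of the regular surfaces of I. Bauer and R. Pignatelli [BP], which are rigid but not infinitesimally rigid, then $S$ is a non-reduced point. The embedding is then stable, although $H^1(\mathbf M,T')\ne0$.
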